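# The Graybill–Deal estimator is inadmissible: a classification of the admissible equivariant estimators of a common normal mean

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the inverse-variance weighted (Graybill–Deal) estimator of a common normal mean is inadmissible, for any number of samples and all sample sizes at least two. We construct an unbiased estimator whose variance is strictly smaller at every parameter point. We then determine all location-scale equivariant estimators that are admissible among all estimators. They are indexed by ellipsoids in the simplex of weights. In particular, the maximum likelihood and restricted maximum likelihood estimators are inadmissible.

## 1. The problem and the results

Let $X_{ij}\sim N(\mu,\sigma_i^2)$ be independent, for $1\le i\le k$ and $1\le j\le n_i$. Throughout, $k\ge2$, $n_i\ge2$ and $n=\sum n_i$. All parameters are unknown, and we estimate $\mu$ under squared error loss. Put
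$$x_i=\frac1{n_i}\sum_jX_{ij},\qquad s_i=\frac1{n_i}\sum_j(X_{ij}-x_i)^2,\qquad q_i(t)=s_i+(x_i-t)^2 .$$
By the Rao–Blackwell theorem it suffices to consider nonrandomized functions of $v=(x,s)\in\mathbb R^k\times(0,\infty)^k$. An estimator is *equivariant* if $\delta(\rho x+t\mathbf 1,\rho^2s)=\rho\,\delta(x,s)+t$ for all $\rho>0$ and $t\in\mathbb R$.

The standard estimator is that of Graybill and Deal [5]:
$$\delta_{GD}=\frac{\sum_i a_ix_i/s_i}{\sum_i a_i/s_i},\qquad a_i=n_i-1. \tag{1}$$
It is the usual estimator in fixed-effect meta-analysis and in interlaboratory studies.

### Previous results

Whether $\delta_{GD}$ is admissible is a long-standing question. Duanmu, Roy and Schrittesser [3] cite it as a well-known open admissibility problem. The best results I know are the following.

* Sinha and Mouqadem [11] proved weaker optimality properties for two samples. They asked whether $\delta_{GD}$ is admissible among weighted means whose weights depend only on $s$.
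* Duanmu, Roy and Schrittesser [3] proved that it is admissible in that class, for two samples of equal size.
* Pal and Lim [8] proved second-order asymptotic admissibility.
* Improvements are known when the ordering of the variances is given in advance; see Elfessi and Pal [4].
* For $k=2$, Zacks [15] derived the Bayes equivariant estimators, Brown and Cohen [2] improved on the mean of a single sample, and Kubokawa [7] constructed admissible minimax estimators.

Sinha [9] raised the admissibility question for the maximum likelihood estimator.

### New results

Call $\delta$ *strictly dominated* if some estimator has strictly smaller risk at every parameter point.

**Theorem 1.** For any constants $a_i>0$, the estimator (1) is strictly dominated by the unbiased equivariant estimator (9) below.

Let $\Delta=\{\ell\in[0,\infty)^k:\sum\ell_i=1\}$. An *ellipsoid* is a set
$$E=\{c+Lz:z\in\mathbb R^d,\ |z|\le1\}\subset\Delta,$$
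where $L$ is a $k\times d$ matrix of rank $d$ and $0\le d\le k-1$. Points and segments are included. Call $E$ *proper* if every $c_i>0$. Define
$$\delta_E=\operatorname*{arg\,min}_{t\in\mathbb R}\left\{\sqrt{\min_{\ell\in E}\ell\cdot q(t)}+\sqrt{\max_{\ell\in E}\ell\cdot q(t)}\right\}. \tag{2}$$
Lemma 4 shows that the minimizer exists and is unique.

**Theorem 2.** If $E$ is a proper ellipsoid, then $\delta_E$ is admissible among all estimators. Every equivariant estimator that is not almost everywhere equal to such a $\delta_E$ is strictly dominated.

**Corollary 3.** The maximum likelihood and restricted maximum likelihood estimators of $\mu$ are strictly dominated.

To make (2) concrete, write
$$A_\ell=\min_t\ell\cdot q(t)=\ell\cdot s+\sum_i\ell_i(x_i-\ell\cdot x)^2 .$$
For a segment $E=[\alpha,\beta]$, the criterion in (2) is $\sqrt{A_\alpha+(t-\alpha\cdot x)^2}+\sqrt{A_\beta+(t-\beta\cdot x)^2}$. Hence
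$$\delta_{[\alpha,\beta]}=\frac{\sqrt{A_\beta}\;\alpha\cdot x+\sqrt{A_\alpha}\;\beta\cdot x}{\sqrt{A_\alpha}+\sqrt{A_\beta}}. \tag{3}$$
For $k=2$, this two-parameter family, with $x_1$ and $x_2$ removed, is the complete list of admissible equivariant estimators. It contains the mean weighted by the inverse standard deviations $s_i^{-1/2}$.

I claim no priority for individual two-sample members of this family; compare [7, 11]. The new results are the inadmissibility theorems and the classification for every $k$. I make no claim about the numerical size of the improvements.

### Method

Som, Hans and MacEachern [10] give each block of a regression its own scale and mix over these scales. They expose the defects of a procedure through a *conditional information asymptotic*, in which one block grows while the rest of the data stay fixed.

We use that asymptotic in Section 7, with samples as blocks. An admissible equivariant rule must come from a mixture over block scales, and we identify the possible mixing laws. When the sum of squares $s_1$ of one block tends to infinity, each resulting rule keeps a weight of order at least $s_1^{-1/2}$ on that block. The classical rules keep only order $s_1^{-1}$.

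The mixing laws are identified using Lie brackets of Stein identities. We also use Stein's idea of giving up translation equivariance [13], the James–Stein perturbation [6], and Blyth's method [1, 12].

## 2. Preliminaries

Put $\lambda_i=n_i/\sigma_i^2$, $\Lambda=\sum\lambda_i$, $\ell=\lambda/\Lambda$ and $N=(n+1)/2$. The density of $v$ is a constant times $\prod\lambda_i^{n_i/2}\,B\,p$, where
$$B=\prod_i s_i^{(n_i-3)/2},\qquad p=p_{\mu,\lambda}=e^{-\lambda\cdot q(\mu)/2}=e^{-\Lambda(A_\ell+(\ell\cdot x-\mu)^2)/2}.$$
Write $\rho\circ v=(\rho x,\rho^2s)$. A function has *degree* $m$ if $f(\rho\circ v)=\rho^mf(v)$. The measure $B\,dv$ scales by $\rho^n$. Translations and dilations are generated by
$$\mathcal T=\sum_i\partial_{x_i},\qquad \mathcal E=\sum_i(x_i\partial_{x_i}+2s_i\partial_{s_i}).$$

Let $\mathcal Z=\{v:x_1=0,\ s_1=1\}$. Every $v$ is uniquely a translate by $t\mathbf 1$ of $\rho\circ v_0$ with $v_0\in\mathcal Z$. In these coordinates,
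$$B\,dv=2\rho^{n-2}B(v_0)\,dt\,d\rho\,dv_0.$$
Consequently
$$\sqrt\Lambda(\ell\cdot x-\mu)\sim N(0,1),\quad \Lambda A_\ell\sim\chi^2_{n-1}\quad\text{and}\quad v_0\quad\text{are independent.} \tag{4}$$
Integrating out $t$ and $\rho$ shows that an equivariant $\delta$ has risk
$$\frac1\Lambda+C(\lambda)\int_{\mathcal Z}(\delta-\ell\cdot x)^2A_\ell^{-N}B\,dv_0,\qquad C(\lambda)>0. \tag{5}$$

For a smooth estimator $\delta$, define
$$r_i=x_i-\delta,\qquad Y_i=\partial_{x_i}-2r_i\partial_{s_i},\qquad b_i=Y_i\delta,\qquad J=\sum_i r_ib_i,$$
and let $D_iF=\partial_{x_i}F-2\partial_{s_i}(r_iF)$. Since $\partial_{x_i}p=2(x_i-\mu)\partial_{s_i}p$, we have
$$D_ip=2\,\partial_{s_i}\big((\delta-\mu)p\big). \tag{6}$$
We use (6) to integrate by parts, in the manner of Stein [14]. Direct calculation also gives
$$[Y_i,Y_j]=2(b_i\partial_{s_j}-b_j\partial_{s_i}). \tag{7}$$

Call $M>0$ an *invariant density* if $D_iM=0$ for all $i$. In that case $D_i(Mf)=MY_if$, so each $Y_i$ is formally skew-adjoint with respect to $M\,dv$.

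Finally, suppose that $\delta$ has finite risk and that, for one constant $C$ and all parameters,
$$0<\mathbb E[g(\delta-\mu)]<\infty,\qquad \mathbb Eg^2\le C\,\mathbb E[g(\delta-\mu)]. \tag{8}$$
Expanding the square shows that $\delta-g/C$ strictly dominates $\delta$.

## 3. Proof of Theorem 1

Let $\delta$ be (1). Put $W=\sum a_i/s_i$, $w_i=a_i/(s_iW)$ and $q_i=s_i+r_i^2$. The function $r_iW=\sum_ja_j(x_i-x_j)/s_j$ does not depend on $s_i$, so $W$ is an invariant density. Also
$$b_i=w_i(1+2r_i^2/s_i),\qquad J=2\sum_iw_ir_i^3/s_i .$$

The function $J$ is not identically zero. Indeed, take $x=(1,0,\dots,0)$ and let $s_1\to\infty$ with the other $s_i$ fixed. The first term of $J$ is positive and of order $s_1^{-2}$, while the others are $O(s_1^{-3})$.

**The estimator.** Choose a smooth $\psi:\mathcal Z\to[0,1]$ that is even in $x$, not identically zero, and compactly supported in $\{J\ne0\}$. Extend it to a translation-invariant function of degree $0$. Define
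$$F=BJ\psi^4,\qquad G_j=(q\cdot b-Jr_j)F+\sum_iY_i\big((r_iq_j-r_jq_i)F\big),\qquad g=-\frac2B\sum_j\partial_{s_j}G_j .$$
The function $g$ is translation invariant, odd in $x$, and of degree $1$. It involves at most two derivatives of $\psi^4$, so $|g|\le C\sqrt{s_1}\,\psi^2$. On the support of $\psi$, the ratio $J^2/s_1$ is bounded away from zero. Hence $g^2\le C_0J^2\psi^4$ for some constant $C_0>0$. Set
$$\delta^*=\delta-\frac{n-1}{C_0}\,g. \tag{9}$$
This estimator is equivariant and odd, and it has finite variance. It is therefore unbiased.

**An operator identity.** From the definitions,
$$\sum_i Y_i=\mathcal T-2\sum_i r_i\partial_{s_i},\qquad \sum_i r_iY_i=\mathcal E-\delta\mathcal T-2\sum_i q_i\partial_{s_i}.$$
By (7),
$$\sum_{i,j}(r_iq_j-r_jq_i)Y_iY_j=2J\sum_jq_j\partial_{s_j}-2(q\cdot b)\sum_ir_i\partial_{s_i}.$$
Combining these three formulas gives
$$\sum_j(q\cdot b-Jr_j)Y_j-\sum_{i,j}(r_iq_j-r_jq_i)Y_iY_j=(q\cdot b)\mathcal T-J(\mathcal E-\delta\mathcal T).$$

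Take formal adjoints with respect to $W\,dv$ and apply them to $F$. The left side gives $-\sum_jY_jG_j$. The term $(q\cdot b)\mathcal T$ gives zero, by translation invariance. For the last term, $WJF$ is translation invariant of degree $n-3k$, and $\operatorname{div}(\mathcal E-\delta\mathcal T)=3k-1$. Thus
$$-\sum_jY_jG_j=(n-1)JF. \tag{10}$$

**The risk.** Multiply the $j$th identity in (6) by $G_j$, integrate by parts, and sum over $j$. By (10),
$$\mathbb E[g(\delta-\mu)]=(n-1)\,\mathbb E[J^2\psi^4]>0 .$$

There are no boundary terms. On the support of $G_j$ we have $s_i\asymp s_1$ and $|x_i-x_1|\le C\sqrt{s_1}$, and $G_j$ has degree $n-3k+3$. A smooth cutoff at $s_1\asymp\varepsilon^2$ therefore causes an error of order $\varepsilon^{3k-1}\varepsilon^{-2}\varepsilon^{n-3k+3}=\varepsilon^n$. At infinity, $p$ decays exponentially.

It follows that, at every parameter point,
$$\operatorname{Var}\delta-\operatorname{Var}\delta^*\ge\frac{(n-1)^2}{C_0}\,\mathbb E[J^2\psi^4]>0.\qquad\blacksquare$$

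## 4. Block scale mixtures and ellipsoids

For a probability measure $\pi$ on the closed simplex $\Delta$, define
$$M_\pi=\int A_\ell^{-N}d\pi(\ell),\qquad \delta_\pi=\frac1{M_\pi}\int(\ell\cdot x)\,A_\ell^{-N}d\pi(\ell).$$
Both functions are smooth, because $A_\ell\ge\min_is_i$. These are the Bayes equivariant rules of [15], extended to $k$ samples and to priors with boundary mass.

Fix an ellipsoid $E$. Since $E\subset\Delta$, the rows $L_i$ of $L$ satisfy $|L_i|\le c_i$ and $\sum L_i=0$. For $y\in\mathbb R^d$, put
$$y_0=\sqrt{1+|y|^2},\qquad z=y/y_0,\qquad \ell(y)=c+Lz,\qquad Q(y)=y_0^2A_{\ell(y)} .$$
If $d=0$, integration over $y$ means evaluation at the single point.

**Lemma 4.** The minimizer in (2) exists and is unique. It equals $\ell^*\cdot x$ for a data-dependent $\ell^*\in E$ with
$$\ell_i^*\ge c_i\sqrt{\min_jq_j(\delta_E)\big/\max_jq_j(\delta_E)}. \tag{11}$$
For every positive measurable $\phi$ with $\int\phi(Q)\,dy<\infty$,
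$$\ell^*=\frac{\int\ell(y)\,\phi(Q(y))\,dy}{\int\phi(Q(y))\,dy}. \tag{12}$$

*Proof.* The points $\mathbf y=(y_0,y)$ form the upper sheet of the hyperboloid $y_0^2-|y|^2=1$. Its Lorentz-invariant measure is $dy/y_0$. The function
$$Q=y_0\sum_i(c_iy_0+L_i\cdot y)(s_i+x_i^2)-\big((cy_0+Ly)\cdot x\big)^2$$
is a quadratic form in $\mathbf y$. On the sheet we have $Q\ge y_0^2\min s_i$, so $Q$ has a minimizer $\mathbf y^*$ there.

Stationarity says that $\mathbf y^*$ is $Q$-orthogonal to its Lorentz complement. Consider the linear map that fixes $\mathbf y^*$ and negates this complement. It preserves $Q$, the sheet, and the invariant measure. Therefore $\int\mathbf y\,\phi(Q)\,dy/y_0$ is a positive multiple of $\mathbf y^*$. This proves that $\mathbf y^*$ is unique, and it gives (12) with $\ell^*=\ell(y^*)$.

It follows that $(c+Lz)\cdot q(t)/(1-|z|^2)$ has the unique joint minimizer $(z,t)=(z^*,\ell^*\cdot x)$. Now minimize over $z$ first. Let $a$ and $a'$ be the minimum and maximum of $\ell\cdot q(t)$ over $E$. Optimizing the direction of $z$ leaves
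$$\frac12\left(\frac a{1-|z|}+\frac{a'}{1+|z|}\right).$$
Its minimum is $(\sqrt a+\sqrt{a'})^2/4$, attained at $1-|z|=2\sqrt a/(\sqrt a+\sqrt{a'})\ge\sqrt{a/a'}$. This identifies $\ell^*\cdot x$ as the unique minimizer in (2). Finally, $\ell_i^*\ge c_i(1-|z^*|)$ gives (11). $\blacksquare$

Let $\pi_E$ be the law of $c+Lz$ when $z$ has density proportional to $(1-|z|^2)^{N-1-d/2}$ on the unit ball. Since $dz=y_0^{-d-2}dy$, we have $A_\ell^{-N}d\pi_E\propto Q^{-N}dy$. Hence (12) gives
$$\delta_{\pi_E}=\delta_E. \tag{13}$$

## 5. Theorem 2: all other equivariant estimators are dominated

The second assertion of Theorem 2 follows from (13) and the next three propositions.

**Proposition 5.** An equivariant $\delta$ that is not strictly dominated equals some $\delta_\pi$ almost everywhere.

*Proof.* The estimator $x_1$ has finite risk, and $A_\ell\asymp A_{\ell'}$ for fixed interior points $\ell,\ell'$ of $\Delta$. By (5), the risk of $\delta$ is therefore finite everywhere or infinite everywhere. In the second case $x_1$ strictly dominates it. So the risk is finite, and $\delta$ is locally square integrable on $\mathcal Z$.

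For $h\in C_c(\mathcal Z)$, put
$$\Gamma_h(\ell)=\int_{\mathcal Z}h\,(\delta-\ell\cdot x)A_\ell^{-N}B\,dv_0 .$$
These functions form a linear subspace of $C(\Delta)$. Suppose some $\Gamma_h$ is strictly positive on $\Delta$. Extend $h$ to be translation invariant of degree $1$. The integral $\int h^2A_\ell^{-N}B\,dv_0$ is bounded on $\Delta$, so by (5), $\delta-\varepsilon h$ strictly dominates $\delta$ for small $\varepsilon>0$.

The subspace therefore misses the open cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, some probability measure $\pi$ annihilates every $\Gamma_h$. Fubini's theorem then gives $\int(\delta-\ell\cdot x)A_\ell^{-N}d\pi=0$ almost everywhere. $\blacksquare$

**Proposition 6.** If $\delta_\pi$ is not strictly dominated, then $\pi=\pi_E$ for some ellipsoid $E$.

*Proof.* Write $\delta=\delta_\pi$, $M=M_\pi$ and $\eta_\ell=\ell\cdot x-\delta$. We have $\partial_{s_i}A_\ell=\ell_i$ and $\partial_{x_i}A_\ell=2\ell_i(x_i-\ell\cdot x)$. Hence
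$$D_iA_\ell^{-N}=-2\partial_{s_i}(\eta_\ell A_\ell^{-N}),\qquad Y_iA_\ell=-2\ell_i\eta_\ell .$$
Since $\int\eta_\ell A_\ell^{-N}d\pi=0$, the first formula shows that $M$ is an invariant density. Applying $Y_i$ to the same equation gives
$$b_i=\frac1M\int\ell_i\Big(1+\frac{2N\eta_\ell^2}{A_\ell}\Big)A_\ell^{-N}d\pi,\qquad J=\frac{2N}M\int\eta_\ell^3A_\ell^{-N-1}d\pi. \tag{14}$$
In particular $\sum b_i\ge1$, so the one-form
$$\omega=\sum_ib_i\,(ds_i+2r_i\,dx_i)$$
vanishes nowhere. By (7), its kernel is spanned by the fields $Y_i$ and $[Y_i,Y_j]$.

**Step 1: $\ker\omega$ is involutive.** Suppose it is not. Then the $Y_i$ and their iterated brackets span the tangent space on some nonempty open set $U$. After shrinking $U$, we can write $\mathcal E=\sum_iP_iY_i$ there, where the $P_i$ are differential operators with smooth coefficients.

Fix a parameter, put $e=(\delta-\mu)p$, and define
$$\bar p(v)=\int_0^\infty\rho^{n+1}p(\rho\circ v)\,d\rho,\qquad \bar e(v)=\int_0^\infty\rho^{n}e(\rho\circ v)\,d\rho .$$
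Because $p_{\mu,\lambda}(\rho\circ v)=p_{\mu/\rho,\rho^2\lambda}(v)$, identity (6) gives $MY_i(\bar p/M)=2\partial_{s_i}\bar e$.

The degree of $\bar p$ is $-n-2$, whereas the degree of $M$ is $-n-1$. Thus $\mathcal E(\bar p/M)=-\bar p/M$, and on $U$,
$$\bar p=-M\sum_iP_i\big(2M^{-1}\partial_{s_i}\bar e\big)=:\mathcal D\bar e .$$
The differential operator $\mathcal D$ does not depend on the parameter. Let $m\ge1$ bound its order, and let $\mathcal D^*$ be its formal adjoint for $dv$.

Choose a nonzero $\psi\in C_c^\infty(U)$ with $0\le\psi\le1$. Put $h=B^{-1}\mathcal D^*(B\psi^{2m})$, so that $|h|\le C\psi^m$. Define
$$g(v)=\int_0^\infty h(\rho^{-1}\circ v)\,d\rho,\qquad P(v)=\int_0^\infty\rho\,\psi^{2m}(\rho^{-1}\circ v)\,d\rho .$$
Changing variables and integrating by parts,
$$\int g\,e\,B\,dv=\int h\,\bar e\,B\,dv=\int\psi^{2m}\bar p\,B\,dv=\int P\,p\,B\,dv.$$
So $\mathbb E[g(\delta-\mu)]=\mathbb EP$. This is positive, and it is finite because $P\le Cs_1$.

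The set $\{\rho:\rho^{-1}\circ v\in\operatorname{supp}\psi\}$ has $d\rho/\rho$-measure bounded uniformly in $v$. The Cauchy–Schwarz inequality therefore gives $g^2\le CP$. Hence (8) holds, which contradicts the hypothesis.

**Step 2: $J$ vanishes near each point $(0,s)$.** Near such a point, use the coordinates
$$q_1(\delta),\dots,q_k(\delta),\quad\delta,\quad x_2-x_1,\dots,x_k-x_1 .$$
These are coordinates because $dq_i=ds_i$ at the point and $\mathcal T\delta=1$. In them,
$$\omega=\sum_ib_i\,dq_i+2J\,d\delta .$$
By Step 1 and the Frobenius theorem, $\omega=\varphi\,df$ on a small coordinate box, with $\varphi$ nowhere zero. The displayed formula shows that $f$ does not depend on the differences $x_i-x_1$. Neither, then, does $\partial f/\partial\delta=2J/\varphi$. When the differences are zero we have $r=0$, and so $J=0$. Hence $J=0$ throughout the box.

**Step 3: identification of $\pi$.** Let $c=\int\ell\,d\pi$. Fix $\xi\in\mathbb R^k$, and let $V=(\ell-c)\cdot\xi$ with $\ell\sim\pi$. For small $|u|$, take
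$$s=\mathbf 1+u\big(\xi-(c\cdot\xi)\mathbf 1\big),\qquad x=\varepsilon\xi .$$
Divide the equation $J=0$ by $\varepsilon^3$ and let $\varepsilon\to0$. By (14),
$$\mathbb E\big[(V-w(u))^3(1+uV)^{-N-1}\big]=0,\qquad w(u)=\frac{\mathbb E[V(1+uV)^{-N}]}{\mathbb E[(1+uV)^{-N}]}. \tag{15}$$

Here $w(0)=0$. The coefficient of $u^j$ on the left of (15) is $\binom{-N-1}{j}\mathbb EV^{j+3}$ plus a universal polynomial in lower moments. The binomial coefficient is nonzero. So the law of a bounded, centered solution of (15) is determined by its variance.

Let $Z$ have density proportional to $(1-z^2)^{N-3/2}$ on $(-1,1)$. Its variance is $1/(2N)$. We check that $Z$ satisfies (15). Substitute $z=\tanh t$. For $|u|<1$, the function
$$G(t)=\frac{1+uz}{1-z^2}=\frac{1+\cosh2t+u\sinh2t}{2}$$
is symmetric about the point $t_0$ with $\tanh2t_0=-u$. Put $w=\tanh t_0$. Then $\mathbb E[(Z-w)(1+uZ)^{-N}]$ and $\mathbb E[(Z-w)^3(1+uZ)^{-N-1}]$ are constant multiples of
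$$\int\sinh(t-t_0)\,G^{-N}dt\qquad\text{and}\qquad\int\sinh^3(t-t_0)\,G^{-N-1}dt .$$
Both vanish by symmetry. Thus $Z$, and every multiple of $Z$, satisfies (15).

Choose $L$ of full column rank $d$ with $LL^{\mathsf T}=2N\operatorname{Cov}_\pi(\ell)$. We have shown that $(\ell-c)\cdot\xi$ has the law of $|L^{\mathsf T}\xi|Z$ for every $\xi$. The radial density proportional to $(1-|z|^2)^{N-1-d/2}$ on the unit ball of $\mathbb R^d$ has the law of $Z$ as its one-dimensional marginal. By the Cramér–Wold theorem, $\pi$ is the law of $c+Lz$ under that density. Its support $E$ lies in $\Delta$, and $\pi=\pi_E$. $\blacksquare$

If $E$ is not proper, then $\pi_E$ is carried by a face of $\Delta$. The last proposition excludes this case.

**Proposition 7.** If $\pi$ is carried by a face $\{\ell_i=0\}$, then $\delta_\pi$ is strictly dominated.

*Proof.* Take $i=k$. Then $\delta=\delta_\pi$ depends only on the first $k-1$ samples. It is odd in $x$ and lies in the convex hull of their means. Let $\chi$ be the indicator of the event
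$$\tfrac12\le s_i/s_1\le2\quad\text{and}\quad(x_i-x_1)^2\le s_1\qquad\text{for all }i<k.$$
For $K\ge1$ and $m=n_k+1$, write
$$H(t)=t^2+n_kq_k(t)+Ks_1=m|t-\zeta|^2 .$$
The complex root $\zeta$ depends only on $s_1$ and sample $k$, and $m(\operatorname{Im}\zeta)^2\ge Ks_1$. Put
$$\gamma(t)=\frac{H'(t)}{2H(t)}=\operatorname{Re}\frac1{t-\zeta},\qquad g=\chi\,s_1\,\gamma(\delta).$$
We verify (8) for large $K$. All constants below are independent of $K$ and of the parameter.

By scaling, assume $\sum_{i<k}\lambda_i=1$, and apply (4) to the first $k-1$ samples. Then
$$\theta:=\delta-\mu=\xi+\eta,$$
where $\xi\sim N(0,1)$ is independent of $(\eta,s_1,\chi,\text{sample }k)$. On $\{\chi=1\}$ we have $|\eta|\le2\sqrt{s_1}$. On the same event, given $v_0$, the variable $s_1$ is a $\chi^2_{n-n_k-1}$ variable times a number in $[1/3,2]$.

Let $S=\sum_j(X_{kj}-\mu)^2$, and put
$$H_0=H(\mu)=\mu^2+S+Ks_1,\qquad I_a=\mathbb E[\chi s_1^a/H_0].$$
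Then $0<I_1<\infty$. The ratio $H_0/(\mu^2+S+K)$ lies between $\min(1,s_1)$ and $\max(1,s_1)$. Also $S$ is independent of the first $k-1$ samples, and $n-n_k-1\ge1$. Therefore
$$I_a\le C_aI_1\qquad\text{for every }a>\tfrac12. \tag{16}$$

Insert the exact expansion
$$\gamma(\delta)=\gamma(\mu)+\theta\gamma'(\mu)+\operatorname{Re}\frac{\theta^2}{(\mu-\zeta)^2(\delta-\zeta)}$$
into $\mathbb E[g\theta]$, and consider the three terms in turn.

*First term.* It contributes zero, as one sees by reflecting the first $k-1$ samples about $\mu$.

*Second term.* We have $H'(\mu)/2=\mu-\sum_j(X_{kj}-\mu)$. By spherical symmetry, its conditional mean square given $S$ is $\mu^2+S$. The conditional mean of $\gamma'(\mu)$, given $S$ and the other samples, is thus
$$\frac m{H_0}-\frac{2(\mu^2+S)}{H_0^2}\ge\frac{m-2}{H_0}\ge\frac1{H_0}.$$
The mean of $\theta^2$ over $\xi$ is at least $1$. So this term contributes at least $I_1$.

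*Third term.* Use the two bounds
$$|\delta-\zeta|\ge(Ks_1/m)^{1/4}|\delta-\operatorname{Re}\zeta|^{1/2},\qquad\sup_{a\in\mathbb R}\mathbb E\big[(1+|\xi|^3)|\xi-a|^{-1/2}\big]<\infty .$$
Integrating over $\xi$ first shows that this term contributes at most $CK^{-1/4}(I_{3/4}+I_{9/4})$ in absolute value.

By (16), we can fix $K$ so that $\mathbb E[g\theta]\ge I_1/2$ for all parameters. Finally, $|\mu-\zeta|/|\delta-\zeta|\le1+|\theta|\sqrt{m/s_1}$, and so
$$g^2\le C\chi\,(s_1^2+s_1\theta^2)/H_0 .$$
Hence $\mathbb Eg^2\le C(I_1+I_2)\le C'I_1$, which proves (8). $\blacksquare$

## 6. Theorem 2: the ellipsoid estimators are admissible

Let $E$ be proper and write $\delta=\delta_E$. In the notation of Section 4, set
$$\lambda(y)=y_0^2\,\ell(y),\qquad \Pi(dy)=y_0\prod_i\lambda_i(y)^{-n_i/2}\,dy .$$
Under the prior $d\mu\,\Pi(dy)$, the posterior density of $y$ is proportional to $e^{-Q(y)/2}$. Given $y$, the posterior of $\mu$ is $N(\ell(y)\cdot x,\,y_0^{-2})$. By (12), the posterior mean of $\mu$ is $\delta$.

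**A moment bound.** We claim that
$$\int\mathbb E_{\mu,\lambda(y)}|\delta-\mu|^j\,\Pi(dy)<\infty\qquad(j=2,4). \tag{17}$$
We have $\lambda_i(y)\ge c_i/(1+|z|)\ge c_i/2$, and $\delta$ lies in the convex hull of the $x_i$. So the integrands are bounded. This settles $d=0$.

For $d\ge1$ we use the following consequence of $n_i\ge2$. On any set where $a$ coordinates of $\ell(y)$ are bounded away from zero, the density of $\Pi$ is $O(y_0^{1-2a})$.

Suppose $d\ge2$. If $c+Lz\in E$ has a nonempty set $I$ of zero coordinates, then $|L_i|\le c_i$ forces $L_i=-c_iz$ for $i\in I$. The rows of $L$ sum to zero, so $d=\operatorname{rank}L\le1+(k-|I|-1)=k-|I|$. Thus every point of $E$ has at least $d$ positive coordinates. By compactness, the density of $\Pi$ is $O(y_0^{1-2d})$, which is integrable on $\mathbb R^d$.

Suppose $d=1$, and let $\ell(y)$ approach an endpoint $\alpha$ of $E=[\alpha,\beta]$. If $\alpha$ is not a vertex of $\Delta$, the density is $O(y_0^{-3})$, which is integrable. Otherwise relabel so that $\alpha=(1,0,\dots,0)$. The density is then $O(y_0^{-1})$, and
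$$\lambda_1\asymp y_0^2,\qquad\lambda_2\le c_2,\qquad A_\alpha=s_1,\qquad A_\beta\ge2c_2s_2.$$
By (3),
$$|\delta-x_1|\le C\max_i|x_i-x_1|\,\min\big(1,\sqrt{s_1/s_2}\big)\le C\max_i|x_i-x_1|\,(s_1/s_2)^{1/16}.$$
Now $x$ and $s$ are independent, and $\mathbb E(s_1/s_2)^{1/4}=C(\lambda_2/\lambda_1)^{1/4}$. So the fourth moment of $\delta-\mu$ is $O(y_0^{-1/2})$, and the second is $O(y_0^{-1/4})$. This proves (17).

**Blyth's argument.** Let $h(\mu)=e^{-|\mu|/T}$, so that $\int h'^2=1/T$. By (17), $\delta$ has finite integrated risk under $h^2\,d\mu\,\Pi(dy)$.

Let $\mathfrak m(v)$ and $\langle\cdot\rangle$ denote the marginal density and the posterior expectation under $d\mu\,\Pi(dy)$. No estimator can lower the integrated risk of $\delta$ under $h^2\,d\mu\,\Pi(dy)$ by more than
$$\mathcal R_T=\int\mathfrak m(v)\,\frac{\langle(\mu-\delta)h^2\rangle^2}{\langle h^2\rangle}\,dv .$$
Let $\mu'$ be an independent posterior copy of $\mu$. Then $\langle(\mu-\delta)h^2\rangle=\frac12\langle(\mu-\mu')(h(\mu)^2-h(\mu')^2)\rangle$. The Cauchy–Schwarz inequality gives
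$$\mathcal R_T\le\int\mathfrak m(v)\,\big\langle(\mu-\mu')^2(h(\mu)-h(\mu'))^2\big\rangle\,dv .$$

Translating $v$ leaves $\mathfrak m$ unchanged and translates the posterior. Also
$$\int(h(\mu+t)-h(\mu'+t))^2\,dt\le(\mu-\mu')^2/T.$$
Integrating first along translations, we obtain
$$\mathcal R_T\le\frac{16}T\int_{\{x_1=0\}}\mathfrak m\,\langle(\mu-\delta)^4\rangle=\frac{16}T\int\mathbb E_{0,\lambda(y)}[\delta^4]\,\Pi(dy).$$
By (17), $\mathcal R_T\to0$ as $T\to\infty$.

Suppose the risk of $\delta'$ is nowhere larger than that of $\delta$. Then $(\delta+\delta')/2$ improves on the risk of $\delta$ by at least $\frac14\mathbb E(\delta-\delta')^2$. Consequently
$$\iint\mathbb E_{\mu,\lambda(y)}(\delta-\delta')^2\,h(\mu)^2\,d\mu\,\Pi(dy)\le4\mathcal R_T .$$
The left side is nondecreasing in $T$, so it is zero. All sampling densities are positive, so $\delta'=\delta$ almost everywhere. Thus $\delta$ is admissible, and Theorem 2 is proved. $\blacksquare$

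## 7. The conditional information asymptotic: proof of Corollary 3

We let the sum of squares of one block diverge while the rest of the data stay bounded. For $T\ge1$, consider the box
$$\mathcal B_T=\{T\le s_1\le2T,\ \ 1\le x_1\le2,\ \ 1\le s_j\le2\text{ and }0\le x_j\le1/T\text{ for }j\ge2\}.$$
It has positive measure. On it, $\delta_E\in[0,2]$ and $1\le q_j(\delta_E)\le2T+4$ for all $j$. So (11) gives
$$\delta_E\ge\ell_1^*\ge\frac{c_1}{\sqrt{2T+4}} .$$
Together with Theorem 2, this yields a general test:

> If $\delta$ is equivariant and $\sup_{\mathcal B_T}|\delta|=o(T^{-1/2})$, then $\delta$ is strictly dominated.

The likelihood equations show that the maximum likelihood estimator is a weighted mean $\delta=\sum w_ix_i$ with
$$w_i\propto \frac{n_i}{q_i(\delta)}.$$
The restricted likelihood is $\prod\lambda_i^{n_i/2}\Lambda^{-1/2}e^{-\Lambda A_\ell/2}$. Its stationarity equations give a weighted mean with
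$$w_i\propto\frac{n_i-w_i}{q_i(\delta)}.$$

Both estimators are equivariant, with any ties broken equivariantly, and both have positive weights summing to one. On $\mathcal B_T$ we have $q_1(\delta)\ge T$ and $q_2(\delta)\le6$. Hence $w_1=O(1/T)$ and $\delta=O(1/T)$, so the test applies to both. $\blacksquare$

The test also applies to (1). This gives a second proof that the Graybill–Deal estimator is inadmissible.

## References

1. C. R. Blyth, On minimax statistical decision procedures and their admissibility, *Ann. Math. Statist.* 22 (1951).
2. L. D. Brown and A. Cohen, Point and confidence estimation of a common mean and recovery of interblock information, *Ann. Statist.* 2 (1974).
3. H. Duanmu, D. M. Roy and D. Schrittesser, Admissibility is Bayes optimality with infinitesimals, arXiv:2112.14257.
4. A. Elfessi and N. Pal, A note on the common mean of two normal populations with order restricted variances, *Comm. Statist. Theory Methods* 21 (1992).
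5. F. A. Graybill and R. B. Deal, Combining unbiased estimators, *Biometrics* 15 (1959).
6. W. James and C. Stein, Estimation with quadratic loss, *Proc. Fourth Berkeley Symp.* 1 (1961).
7. T. Kubokawa, Admissible minimax estimation of a common mean of two normal populations, *Ann. Statist.* 15 (1987), 1245–1256.
8. N. Pal and W. K. Lim, A note on second-order admissibility of the Graybill–Deal estimator of a common mean of several normal populations, *J. Statist. Plann. Inference* 63 (1997).
9. B. K. Sinha, Is the maximum likelihood estimate of the common mean of several normal populations admissible?, *Sankhyā Ser. B* 40 (1978/79).
10. A. Som, C. M. Hans and S. N. MacEachern, Block hyper-$g$ priors in Bayesian regression, arXiv preprint (2014).
11. B. K. Sinha and O. Mouqadem, Estimation of the common mean of two univariate normal populations, *Comm. Statist. Theory Methods* 11 (1982).
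12. C. Stein, The admissibility of Pitman's estimator of a single location parameter, *Ann. Math. Statist.* 30 (1959).
13. C. Stein, Inadmissibility of the usual estimator for the variance of a normal distribution with unknown mean, *Ann. Inst. Statist. Math.* 16 (1964), 155–160.
14. C. Stein, Estimation of the mean of a multivariate normal distribution, *Ann. Statist.* 9 (1981).
15. S. Zacks, Bayes and fiducial equivariant estimators of the common mean of two normal distributions, *Ann. Math. Statist.* 41 (1970), 59–69.
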